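# The Strauss conjecture for nontrapping obstacles in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove small-data global existence for $\Box u=|u|^p$, $p_c<p<\frac{n+3}{n-1}$, outside any smooth nontrapping obstacle in every dimension $n\ge5$. No symmetry or convexity is assumed. The main new ingredient is a spectral cluster estimate on arbitrary compact manifolds with smooth boundary, sharp up to $\lambda^\epsilon$ in $L^r$ for $r\ge\frac{2(n-1)}{n-3}$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be the exterior of a smooth compact obstacle, possibly empty, contained in $\{|x|<R\}$. Let $\mathrm g$ be a smooth metric that is Euclidean for $|x|\ge R$. Let $B$ be the Dirichlet or Neumann boundary operator, and put $\Box=\partial_t^2-\Delta_{\mathrm g}$. We study
$$\Box u=F_p(u),\qquad Bu=0,\qquad (u,u_t)|_{t=0}=(u_0,u_1),\tag{1}$$
where $F_p\in C^1(\mathbb R)$, $F_p(0)=0$ and $|F_p'(u)|\le C|u|^{p-1}$. The Strauss exponent $p_c$ is the positive root of $(n-1)p^2-(n+1)p-2=0$.

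Our only geometric assumption is that of Hidano, Metcalfe, Smith, Sogge and Zhou [HMSSZ].

**Hypothesis B.** For each $R_0$, if $\Box u=F$, $Bu=0$, and $u_0,u_1,F$ vanish for $|x|>R_0$, then
$$\|(u,\partial_{t,x}u)\|_{L^2(\mathbb R_+\times\{|x|<R_0\})}\lesssim\|u_0\|_{H^1}+\|u_1\|_{L^2}+\|F\|_{L^2L^2}.$$

For $n\ge3$ this holds for all nontrapping Euclidean obstacles with either boundary condition, and for nontrapping $(\Omega,\mathrm g)$ with the Dirichlet condition; see [HMSSZ, §1].

**Previous results.** In Minkowski space, Georgiev, Lindblad and Sogge [GLS] proved global existence for $p_c<p\le\frac{n+3}{n-1}$ in all dimensions, following work of John, Glassey, Zhou and Lindblad–Sogge. Outside nontrapping obstacles, existence down to $p_c$ is known for $n=4$ [DMSZ], for $n=3,4$ [HMSSZ] and for $n=2$ [SSW]. The extension to asymptotically flat backgrounds in [MW] also concerns $n=3,4$.

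For $n\ge5$, Metcalfe and Sogge [MS] treated quadratic nonlinearities, but in these dimensions $p_c<2$. To my knowledge, existence down to $p_c$ for general data was open for every $n\ge5$, even outside a ball. For the Dirichlet problem with $F_p=|u|^p$, Zhou and Han [ZH] proved blow-up when $1<p<p_c$.

**Theorem 1.** *Let $n\ge5$, assume Hypothesis B, and let $p_c<p<\frac{n+3}{n-1}$. Suppose that $(u_0,u_1)\in H^2_B\times H^1_B$ is supported in $|x|\le R$ and has sufficiently small norm. Then (1) has a global solution $u\in C(\mathbb R_+;H^1_B)\cap C^1(\mathbb R_+;L^2)$. For some $\gamma>\frac1{p(p+1)}$,*
$$(1+|t^2-|x|^2|)^\gamma u\in L^{p+1}(\mathbb R_+\times\{|x|>2R\}).$$
*The solution is unique in a small ball of the space $\mathcal X$ defined in §2.4.*

Here $H^s_B$ is the Sobolev scale of $\Delta_{\mathrm g}$ with boundary condition $B$, and $R\ge10$ may be as large as we like. The range of $p$ is the same as in [HMSSZ]. Unlike [HMSSZ], we assume compactly supported data.

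Since $p_c\to1$ as $n\to\infty$, the equation can be differentiated only about once. In high dimensions the known estimates near a general boundary then lose too many derivatives. We therefore prove the following.

**Theorem 2.** *Let $(M,\mathrm g)$ be a compact manifold of dimension $n\ge4$ with smooth boundary, with Dirichlet or Neumann conditions. For every $\epsilon>0$ and $\lambda\ge1$,*
$$\big\|1_{[\lambda,\lambda+1]}(\sqrt{-\Delta_{\mathrm g}})\big\|_{L^2\to L^r}\lesssim_\epsilon\lambda^{n(\frac12-\frac1r)-\frac12+\epsilon},\qquad \frac{2(n-1)}{n-3}\le r\le\infty.$$

The exponent is optimal apart from $\epsilon$. Smith and Sogge [SS2] proved the bound with $\epsilon=0$ for $r\ge4$, so Theorem 2 is new for $n\ge6$. They identified $r\ge\frac{6n+4}{3n-4}$ as the best possible range. Their threshold and ours are both $2+\frac4n+O(n^{-2})$.

**Method.** Section 2 deduces Theorem 1 from Theorem 2. The weighted estimate of [GLS] is transferred to $\Omega$, at the cost of one unweighted time derivative. The gluing follows [SS1, Bu, HMSSZ], and the use of spectral clusters for nonlinear waves goes back to [BLP].

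Sections 3 and 4 prove Theorem 2. An induction on time scales removes the places where the boundary curvature degenerates along a ray. Elsewhere we construct approximate constants of motion that respect the boundary condition, in the spirit of the formal part of Melrose's equivalence of glancing hypersurfaces [Me]. Counting wave packets, as in [KT], then gives dispersion in all tangential directions.

We use the standard semiclassical calculus [Z]. The notation of Section 2 is independent of that of Sections 3 and 4.

## 2. Theorem 2 implies Theorem 1

Put $q=p+1$, $q_0=\frac{2(n+1)}{n-1}>q$ and $\delta=\frac12-\frac1q$. Define
$$\gamma_*=n\delta-\tfrac12,\qquad\beta=\tfrac12\big(1-(n+1)\delta\big)>0,\qquad a=(n-1)\delta<1.$$
Then
$$a=\gamma_*+\tfrac1q=2\gamma_*+2\beta=\tfrac2q-2\beta.\tag{2}$$
The condition $p>p_c$ is equivalent to $\frac1{pq}<\gamma_*$. Fix $\gamma\in(\frac1{pq},\gamma_*)$ with $p\gamma<\frac12$.

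Shift the initial time to $t_0=2R$. Forward solutions and their sources will be supported in $\Gamma=\{t\ge t_0,\ |x|\le t-R\}$. Let $W=t^2-|x|^2$. Let $E$ and $E_0$ be the forward solution operators on $\Omega$ and on Minkowski space. A bound for $\|u\|_{LE}$ means a bound for $\|\psi u\|_{L^2H^{1/2}}+\|\psi u_t\|_{L^2H^{-1/2}}$ for each fixed $\psi\in C_c^\infty$ that is constant near the obstacle.

### 2.1. Free waves

We use four facts.

**(F1)** For $F$ supported in $\Gamma$, we have $\|W^\gamma E_0F\|_{L^q}\lesssim\|W^{p\gamma}F\|_{L^{q'}}$. This is [GLS, Theorem 1.2], which requires $2\le q\le q_0$, $\gamma<\gamma_*$ and $p\gamma>1/q$.

**(F2)** $\|E_0F\|_{L^\infty\dot H^{1/2}}+\|E_0F\|_{L^{q_0}}+\|E_0F\|_{LE}\lesssim\|F\|_{L^1\dot H^{-1/2}+L^{q_0'}}$.

**(F3)** If $G$ has fixed bounded spatial support, then $\|E_0G\|_{L^\infty H^{1/2}}+\|E_0G\|_{L^{q_0}}\lesssim\|G\|_{L^2H^{-1/2}}$. By interpolation,
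$$\|E_0G\|_{L^q(I\times\mathbb R^n)}\lesssim|I|^\beta\|G\|_{L^2H^{-1/2}}.$$

Facts (F2) and (F3) follow from Strichartz's inequality, the Christ–Kiselev lemma [CK], and the estimate $\|\psi e^{it|D|}f\|_{L^2H^s}\lesssim\|f\|_{\dot H^s}$, $s\le\frac{n-1}2$, with its dual. See [HMSSZ, §2].

**(F4)** For small $\epsilon_0>0$, and $F$ supported in $\Gamma$,
$$\|W^{-\frac12-\epsilon_0}v\|_{L^2(\Gamma)}\lesssim\|v\|_{L^\infty\dot H^{1/2}},\qquad\|F\|_{L^1\dot H^{-1/2}}\lesssim\|W^{\frac12+\epsilon_0}F\|_{L^2}.$$
Both follow from $\|W^{-1/2-\epsilon_0}f\|_{L^2(|x|<t-1)}\lesssim t^{-(1+\epsilon_0)/2}\|f\|_{\dot H^{1/2}}$. This is immediate for frequencies above $1$. For lower frequencies, integrate the trace inequality $\int_{|x|=\varrho}|f|^2\lesssim\varrho^{\epsilon_0}\|f\|^2_{\dot H^{(1+\epsilon_0)/2}}$ in $\varrho$.

**Lemma 3.** *Let $F,G$ be supported in $\Gamma$, with $G=0$ for $|x|>6R$, and let $\psi\in C_c^\infty(\mathbb R^n)$. Then*
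$$\|W^\gamma E_0G\|_{L^q}\lesssim\|t^aG\|_{L^2H^{-1/2}}+\|G\|_{L^2H^{1/2}},\tag{3}$$
$$\|t^a\psi E_0F\|_{L^2H^{1/2}}\lesssim\|W^{p\gamma}F\|_{L^{q'}}+\|\psi E_0F\|_{L^2H^{3/2}}.\tag{4}$$

*Proof.* Suppose $G_j$ has bounded spatial support and is supported in $t\in I_j=[j,j+1]$. We claim that
$$\|E_0G_j(t)\|_{L^q(\varrho\le|x|\le\varrho+1)}\lesssim\langle t-j\rangle^{-a}\langle t-j-\varrho\rangle^{-\frac{n-1}2}\|G_j\|_{L^2}.\tag{5}$$
For $|t-j-\varrho|\ge C$ this follows from the explicit fundamental solution. Otherwise, the energy inequality bounds $E_0G_j(t)$, its gradient and its rotational derivatives in $L^2$ by $\|G_j\|_{L^2}$. Sobolev embedding on $[\varrho,\varrho+1]\times S^{n-1}$, or on a ball if $\varrho\le1$, then gives the factor $\langle\varrho\rangle^{-(n-1)\delta}$.

*Proof of (3).* Normalize the right side to be $1$. For dyadic $T$, let $G^T=1_{[T,2T]}(t)G$. Interpolation gives $\|G^T\|_{L^2}\lesssim T^{-a/2}$. By (F3), the contribution of $G^T$ on $t\le8T$ is $O(T^{2\gamma+\beta-a})$.

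On $t\ge8T$, apply (5) to the shells $k\le t-|x|\le k+1$. There $W^\gamma\lesssim t^\gamma T^\gamma\langle k-j\rangle^\gamma$. Since $\frac{n-1}2-\gamma>1$, Young's inequality bounds this contribution by
$$T^\gamma\|t^{\gamma-a}\|_{L^q(8T,\infty)}\|G^T\|_{L^2}\lesssim T^{2\gamma-\gamma_*-a/2}.$$
By (2), both exponents equal $2\gamma-2\gamma_*-\beta<0$. Summing over $T$ gives (3).

*Proof of (4).* Let $z$ be the backward free solution with a source $G$ supported in $[T,2T]\times\operatorname{supp}\psi$. We claim that
$$\|W^{-p\gamma}z\|_{L^q(\Gamma)}\lesssim T^{\beta-2p\gamma}\|G\|_{L^2H^{-1/2}}+T^{-a-p\gamma}\|G\|_{L^2}.\tag{6}$$
Fact (F3) handles bounded $T$, and also the region $t-|x|\ge T/8$.

Consider a shell $k\le t-|x|\le k+1$ with $1\le k\le T/8$. The contribution of $G_j=1_{I_j}G$ vanishes there unless $j-t\gtrsim T$. Also $t^{-1}\lesssim T^{-1}\langle j-2t+k\rangle$. By the time reverse of (5), the $L^q_x$ norm of $W^{-p\gamma}z(t)$ on this shell is at most
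$$CT^{-a-p\gamma}k^{-p\gamma}\sum_j\langle j-2t+k\rangle^{p\gamma-\frac{n-1}2}\|G_j\|_{L^2}.$$
Take the $L^q_t$ norm by Young's inequality, and sum in $k$ using $pq\gamma>1$. This proves (6).

By duality, (6) controls the frequencies of $\psi E_0F$ below $T^{2/q}$. The $H^{3/2}$ norm controls the others. Thus
$$\|\psi E_0F\|_{L^2([T,2T];H^{1/2})}\lesssim\big(T^{\beta-2p\gamma}+T^{\frac1q-a-p\gamma}\big)\|W^{p\gamma}F\|_{L^{q'}}+T^{-\frac2q}\|\psi E_0F\|_{L^2H^{3/2}}.$$
All three exponents are less than $-a$, so (4) follows. ∎

### 2.2. Sources near the obstacle

Embed a large bounded part of $\Omega$ in a compact manifold with boundary, and put $L=-\Delta_{\mathrm g}$. Interpolate Theorem 2 with the trivial $L^2$ bound. Since $(n+1)\delta<1$, spectral clusters have $L^2\to L^q$ norm $O(\lambda^s)$ for some $s<\frac12$.

Fix $\nu\in(2,q]$ with $\frac12-\frac1\nu\le\frac12-s$. For $\hat\phi\in C_c^\infty$, Sobolev embedding in $t$, Plancherel's theorem and Minkowski's inequality give
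$$\|\phi(t)e^{it\sqrt L}f\|^2_{L^q_xL^\nu_t}\lesssim\int\langle\tau\rangle^{1-2s}\|\hat\phi(\tau-\sqrt L)f\|_{L^q}^2\,d\tau\lesssim\|f\|^2_{H^{1/2}}.$$

Let $K=\Omega\cap\{|x|\le2R\}$ and $O=\{|x|>2R\}$. Define
$$\|u\|_{\mathcal Y}^2=\sum_j\Big(\|u\|^2_{L^q_xL^\nu_t(K\times I_j)}+\|u\|^2_{L^{q_0}(I_j\times\{2R<|x|<6R\})}\Big),$$
and let $\mathcal Y'$ be the dual space. On the annulus, the free Strichartz estimate applies for short times by finite propagation speed. Hence, on intervals of length at most $3$, solutions with fixed bounded spatial support satisfy
$$\|u\|_{\mathcal Y}+\|(u,u_t)\|_{C(H^{1/2}\times H^{-1/2})}\lesssim\|\text{data}\|_{H^{1/2}\times H^{-1/2}}+\|\Box u\|_{\mathcal Y'+L^1H^{-1/2}}.\tag{7}$$
The inhomogeneous part follows by duality and the Christ–Kiselev argument. That argument applies because $\nu'<\nu$ and, for disjoint time supports, $\mathcal Y$ has an upper $\ell^\nu$ estimate and $\mathcal Y'$ has a lower $\ell^{\nu'}$ estimate on bounded intervals.

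**Lemma 4.** *Let $\Box u=G$ and $Bu=0$, with $G$ and the data supported in $|x|\le6R$. For $0\le b\le1$,*
$$\|t^bu\|_{\mathcal Y}+\|t^bu\|_{LE}\lesssim\|\mathrm{data}\|_{H^{1/2}\times H^{-1/2}}+\|t^bG\|_{\mathcal Y'+L^2H^{-1/2}}.$$

*Proof.* Solve the equation separately for the data and for each $1_{I_j}G$. Cut each solution off smoothly within one time unit after its source ends. By (7), this reduces us to zero data and $t^bG\in L^2H^{-1/2}$, with $G$ supported in $|x|\le7R$. By (7) again, it suffices to bound the $LE$ norm.

For $b=0$ the bound follows from Hypothesis B by duality and interpolation; see [HMSSZ, §2]. By interpolation in $b$, only $b=1$ remains. We have $tu=E(tG)+2Eu_t$.

Take $\psi\in C_c^\infty$ equal to $1$ on $|x|\le7R$. The case $b=0$ controls $E(tG)$ and $E(\psi u_t)$. It also shows that $(1-\psi)u=E_0G'$ with $G'=[\Delta,\psi]u\in L^2H^{-1/2}$. Put $z=E_0((1-\psi)u_t)$. Then
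$$2z=tE_0G'-E_0(tG')=\int_{s<t}(t-s)\frac{\sin((t-s)|D|)}{|D|}G'(s)\,ds.$$
Between spatial cutoffs, this kernel and its time derivative have norm $O(\langle t-s\rangle^{2-n})$ from $H^{-1/2}$ to $H^{1/2}$ and $H^{-1/2}$ respectively. Young's inequality therefore controls $\|z\|_{LE}$.

Finally, let $\chi_0$ equal $1$ on $|x|\le2R$ and be supported in $|x|<3R$. Then
$$E((1-\psi)u_t)=(1-\chi_0)z-E([\Delta,\chi_0]z),$$
and the case $b=0$ completes the proof. ∎

### 2.3. Global linear estimates

For functions supported in $\Gamma$, define
$$\|u\|_S=\|1_Ku\|_{\mathcal Y}+\|1_Ou\|_{L^{q_0}}+\|W^{-\frac12-\epsilon_0}1_Ou\|_{L^2},$$
$$\|F\|_{S'}=\|1_KF\|_{\mathcal Y'}+\inf_{1_OF=F_1+F_2}\big(\|F_1\|_{L^{q_0'}}+\|W^{\frac12+\epsilon_0}F_2\|_{L^2}\big).$$

**Proposition 5.** *Let $\Box u=F$ and $Bu=0$, with $F$ supported in $\Gamma$ and data supported in $|x|\le R$. Then*
$$\|u\|_S\lesssim\|(u_0,u_1)\|_{H^{1/2}\times H^{-1/2}}+\|F\|_{S'}.\tag{8}$$
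*Moreover,*
$$\begin{aligned}\|u_t\|_S+\|W^\gamma1_Ou\|_{L^q}+\|t^a1_Ku\|_{\mathcal Y}\lesssim{}&\|(u_0,u_1)\|_{H^2_B\times H^1_B}+\|F(t_0)\|_{L^2}+\|F\|_{S'}+\|F_t\|_{S'}\\&+\|W^{p\gamma}1_OF\|_{L^{q'}}+\|t^a1_KF\|_{\mathcal Y'}.\end{aligned}\tag{9}$$

*Proof.* Let $\chi_1$ equal $1$ on $|x|\le5R$ and be supported in $|x|<6R$. Put $w=E_0(1_{|x|>4R}F)$ and $v=u-(1-\chi_0)w$. Then
$$\Box v=1_{|x|\le4R}F-[\Delta,\chi_0]w,\qquad u=(1-\chi_0)w+\chi_1v+E_0([\Delta,\chi_1]v).$$
Apply (F2) and (F4) to $w$. Apply Lemma 4 with $b=0$ to $v$. Apply (F3) and (F4) to the last term. This proves (8), and also bounds $\|w\|_{LE}$ and $\|v\|_{LE}$.

The decomposition commutes with $\partial_t$, and $u_t$ has data $(u_1,\Delta_{\mathrm g}u_0+F(t_0))$. So the right side of (9) controls $\|u_t\|_S$, as well as $w_{tt}$ and $v_{tt}$ in $L^2H^{-1/2}_{\rm loc}$. Now $\Delta w=w_{tt}$ for $|x|<4R$, and $\Delta v=v_{tt}$ for $|x|>4R$. Interior elliptic regularity bounds $w$ and $v$ in $L^2H^{3/2}_{\rm loc}$ in these respective regions.

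We now estimate the weighted norms in order. Fact (F1) bounds $W^\gamma w$ in $L^q$. Estimate (4) bounds $t^a[\Delta,\chi_0]w$ in $L^2H^{-1/2}$. Since $a<2p\gamma$, the right side of (9) bounds $t^a1_{|x|\le4R}F$ in $\mathcal Y'$. Lemma 4 therefore bounds $t^av$ in $\mathcal Y\cap LE$. Since $2\gamma<a$, this handles $\chi_1v$. Estimate (3) handles $E_0([\Delta,\chi_1]v)$. ∎

### 2.4. The iteration

Set
$$\|u\|_{\mathcal X}=\|u\|_S+\|u_t\|_S+\|W^\gamma1_Ou\|_{L^q}+\|t^a1_Ku\|_{\mathcal Y}.$$
Suppose $\|u\|_{\mathcal X}\le1$, and put $V=|u|^{p-1}$ and $m=q/(p-1)$.

On $K$, Sobolev embedding in $t$ bounds $u$ in $L^q_xL^\infty_t(K\times I_j)$, uniformly in $j$. Hence $V$ is bounded in $L^m_xL^\infty_t(K\times I_j)$, and $\frac1m+\frac1q=\frac1{q'}$.

On $O$ we split $V$ by size. Our range of $p$ is exactly the range $0<m-\frac{n+1}2<\frac1p$. As $q\gamma>\frac1p$, we may choose $\epsilon_0$ with $(1+2\epsilon_0)(m-\frac{n+1}2)\le q\gamma$. Then
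$$\iint_{O\cap\{V>W^{-1-2\epsilon_0}\}}V^{\frac{n+1}2}\le\iint_OW^{q\gamma}|u|^q\le1.$$
So $1_OV$ is bounded in $L^{(n+1)/2}+W^{-1-2\epsilon_0}L^\infty$. By Hölder's inequality and homogeneity,
$$\big\||u|^{p-1}v\big\|_{S'}\lesssim\|u\|_{\mathcal X}^{p-1}\|v\|_S,\qquad\big\|t^a1_K|u|^p\big\|_{\mathcal Y'}+\big\|W^{p\gamma}1_O|u|^p\big\|_{L^{q'}}\lesssim\|u\|^p_{\mathcal X}.\tag{10}$$
Also $\|F_p(u_0)\|_{L^2}\lesssim\|u_0\|^p_{H^2}$, since $p\le\frac n{n-4}$.

Let $\varepsilon$ be the norm of the data. Consider the set of $u$ supported in $\Gamma$ with $u(t_0)=u_0$ and $\|u\|_{\mathcal X}\le C\varepsilon$. By weak compactness it is complete in the metric of $S$.

Map $u$ to the solution with source $F_p(u)$ and data $(u_0,u_1)$. Since $\partial_tF_p(u)=F_p'(u)u_t$, estimates (8)–(10) show that for small $\varepsilon$ this map preserves the set and is a contraction in $S$. Its fixed point solves (1).

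By (7) and its free analogue, $u,u_t\in CH^{1/2}_B$ and $u_{tt}\in CH_B^{-1/2}$. Also $u\in CL^q$, so $F_p(u)\in CL^{q'}\subset CH_B^{-1}$. The equation now gives $u\in CH^1_B$. This proves Theorem 1, given Theorem 2. ∎

## 3. Proof of Theorem 2: induction on scales

Put $r=\frac{2(n-1)}{n-3}$ and $s_n=\frac n{n-1}-\frac12$. It suffices to treat this $r$, by interpolation with the case $r=\infty$ in [SS2]. Fix an even $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Unlabelled norms are $L^2$ norms, and *negligible* means $O(h^\infty)$.

### 3.1. Reduction to a recursion

Interior charts are covered by Sogge's estimate [So]. Near the boundary, use normal coordinates $(x,y)\in\mathbb R^{n-1}\times\mathbb R_+$. Extend the tangential metric so that it has bounded derivatives and $\frac12\le(\mathrm g^{ij})\le2$. With $h=1/\lambda$, define
$$G(y)=\Big(\chi(|\xi|/10)\sum\mathrm g^{ij}(x,y)\xi_i\xi_j\Big)^w(x,hD_x),\qquad P=ih\partial_t-h^2D_y^2-G(y).$$
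With the boundary condition at $y=0$, the operator $P$ is self-adjoint on $L^2(\mathbb R\times\mathbb R^n_+)$.

We extend functions to $y<0$ oddly in the Dirichlet case and evenly in the Neumann case. This replaces $G(y)$ by $G(|y|)$. Let $\mathcal S=\chi(|hD_{x,y}|/2)$. The extended coefficients are Lipschitz, so $[P,\mathcal S]=O(h)$.

Let $N(T)$ be the best constant in
$$\|\mathcal Su\|_{L^2_tL^r}\le N(T)\,h^{-s_n}\|u\|_T,\qquad\|u\|_T:=T^{-\frac12}\big(\|u\|+Th^{-1}\|Pu\|\big).$$
Bernstein's inequality and the definition give
$$N(T)\lesssim(T/h)^{1/2},\qquad N(T)\le(T/T')^{1/2}N(T')\quad(T'\le T).\tag{11}$$

*It suffices to prove $N(1)\lesssim_\epsilon h^{-C\epsilon}$ with $C=C(n)$.* To see this, let $f$ be a normalized spectral cluster times a chart cutoff that is independent of $y$ near $y=0$. Then $f$ is bounded in the semiclassical space $H^2_h$. It is an $O(h)$ quasimode of $h^2(D_y^2+\sum\mathrm g^{ij}D_iD_j)-1$, and so is $(1-\mathcal S)f$. By ellipticity, $(1-\mathcal S)f=O(h)$ in $H^2_h$, and hence it is $O(h^{\frac12-s_n})$ in $L^r$. It also follows that $u=\chi(t)e^{-it/h}f$ has $\|u\|_{T}\lesssim1$ for $T=1$, which bounds $\mathcal Sf$.

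**Parameters.** Fix a small $\epsilon>0$ and put $\mu=h^\epsilon$. Fix an integer $J\ge1/\epsilon$. We use scales
$$\mu\ll\sigma'\ll\sigma\ll d_1\ll d_2\ll\theta_0\ll\theta_1\ll\dots\ll\theta_{J-1}\ll1.$$
Each is a fixed positive power of $h$. The exponents are chosen from left to right. Each exponent is at most $\epsilon$ times the preceding one, and is sufficiently small in terms of all preceding ones. Write $A\lessapprox B$ for $A\lesssim_\epsilon\mu^{-C(n)}B$.

**Proposition 6.** *For $h\mu^{-2}\le T\le\mu$,*
$$N(T)\lesssim_\epsilon|\log h|\Big(\mu^{-C(n)}+\sigma^{-1/2}N(\sigma'T)+\sum_{j=1}^{J-1}\theta_j^{-1}N(\theta_{j-1}T)\Big).$$

Each recursive term shrinks $T$ by a factor $\theta\le\theta_{J-1}$, at a cost $O(\theta^{-\epsilon}|\log h|)$. After $O_\epsilon(1)$ steps we reach $h\le T\le h\mu^{-2}$, where $N(T)\lesssim\mu^{-1}$. The total cost is $O(h^{-2\epsilon})$. Hence $N(\mu)\lessapprox1$, and $N(1)\lessapprox1$ by (11). So Theorem 2 follows from Proposition 6.

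To prove the proposition we may assume that $u$ is supported in $|t|\le T$. The general case follows by a partition of unity in time and square summation.

### 3.2. Rescaling and decomposition

Let $U(t)=e^{-itG(0)/h}$ and write $u=Uv$. By Egorov's theorem,
$$U^{-1}PU=ih\partial_t-h^2D_y^2-y\,k^w(t,y,x,hD_x),$$
where $k$ is real and has bounded derivatives for $|t|\le1$.

Let $Y$ run dyadically from $Y_1=C_1T$ down to $Y_0\in[\mu^{-1}\sqrt{hT},2\mu^{-1}\sqrt{hT})$. Here $C_1$ is a large constant. For each $Y$, measure $t$ in units of $T$ and $(x,y)$ in units of $Y$. Put
$$\hbar=hT/Y^2,\qquad\text{so that } h\le\hbar\le\mu^2.$$
In these variables write $\tau=i\hbar\partial_t$, $\eta=\hbar D_y$, $\xi=\hbar D_x$ and $\rho=(x,\xi)$. We use the same letters for the symbols. Then $Th^{-1}U^{-1}PU=\hbar^{-1}\mathcal P$, where
$$\mathcal P=\tau-\eta^2-y\kappa^w,\qquad\kappa(t,y,\rho)=\frac{T^2}Y\,k\Big(Tt,Yy,Yx,\frac YT\xi\Big).$$
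Let $c_j(t,\rho)=\partial_t^j\kappa(t,0,\rho)$. Thus $c_0$ is the rescaled boundary curvature along a boundary geodesic.

For bounded $t$, all derivatives of $\kappa$ and $y\kappa$ are $O(h^{-1})$. Moreover,
$$|\partial_t^j\partial^\alpha_{y,\rho}\kappa|\lesssim T\quad(\alpha\ne0),\qquad|c_j|\lesssim1\quad(j\ge J).\tag{12}$$
So if $c_0,\dots,c_{J-1}$ are $O(1)$ at $(t,\rho)$, then all derivatives of $\kappa$ are $O(1)$ within bounded distance of $(t,0,\rho)$.

A *cutoff of scale $\theta$*, where $\theta\ge\theta_0$, is a real symbol $\pi=\pi_1(y)\pi_2(t,\tau,\rho)$ on $|t|\le3$ such that:

- $\pi_1$ is constant near $0$;
- $y,\tau,c_0,\dots,c_{J-1}$ are $O(1)$ on $\operatorname{supp}\pi$;
- $|\partial_t^j\partial^\alpha_{y,\tau,\rho}\pi|\lesssim\theta^{-j}$.

Set $\mathrm{Op}(\pi)=\chi(t)\pi^w\chi(t)$, using Weyl quantization in $(t,x)$. This operator is bounded, preserves the boundary condition, and satisfies
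$$\hbar^{-1}[\mathcal P,\mathrm{Op}(\pi)]v=i\,\mathrm{Op}(\partial_t\pi)v+O_{L^2}(\|v\|+\|\mathcal Pv\|).\tag{13}$$
The main term comes from $\tau$. The commutator with $y\kappa^w$ is $O(\hbar)$: the terms of its expansion are supported in $\operatorname{supp}\pi$, the leading term contains no $\partial_t\pi$, and a sufficiently high remainder absorbs the global bound $h^{-1}$.

For the commutator with $\eta^2$, put $Q=\mathrm{Op}(\pi_2)$. The identity
$$\eta^2Qv=Q(\tau-y\kappa^w)v-Q\mathcal Pv\tag{14}$$
bounds $\eta^2Qv$, and hence $\eta Qv$, on bounded $y$-intervals. This proves (13).

Now put $q_Y=\chi(y)\chi(\tau)\prod_{j<J}\chi(c_j)$ and write
$$1=(1-q_{Y_1})+\sum_{Y>Y_0}(q_Y-q_{Y/2})+q_{Y_0}.$$

**The term $1-q_{Y_1}$.** Here every $\chi(c_j)$ equals $1$. In the original variables let $Q=\chi(C_1^{-2}(ih\partial_t-G(0)))$. We have $[P,Q]=O(h)$, because $U^{-1}G(y)U$ is Lipschitz in $t$. We must estimate
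$$u'=(1-Q)u,\qquad u''=\chi(t/T)(1-\chi(y/Y_1))Qu.$$

The function $\mathcal Su'$ has bounded spatial frequency and time frequency $|hD_t|\ge C_1^2-\|G(0)\|$. For large $C_1$ it follows that $\|\mathcal Su'\|\lesssim\|P\mathcal Su'\|\lesssim h^{1/2}\|u\|_T$. Bernstein's inequality gives the required bound.

The equation bounds $hD_yQu$, so $\|u''\|_T\lesssim\|u\|_T$. Also $u''$ vanishes near the boundary. The boundaryless endpoint Strichartz estimate [BGT] therefore gives $\|\mathcal Su''\|_{L^2L^{2n/(n-2)}}\lesssim h^{-1/2}\|u\|_T$. Bernstein's inequality again gives the required bound. Together these terms contribute $O(1)$ to $N(T)$.

**The other terms.** Halving $Y$ replaces $(y,\tau,c_j)$ by $(2y,4\tau,2c_j)$. Thus $q_Y-q_{Y/2}$ is a sum of $J+2$ cutoffs of scale $1$. On the support of each, one specified quantity among $|y|,|\tau|,|c_0|,\dots,|c_{J-1}|$ is at least $\frac14$.

If that quantity is $|c_i|$ with $i\ge1$, split the cutoff further. With $\chi_l=\chi(c_l/\theta_l)$, use
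$$1=\prod_{l<i}(1-\chi_l)+\sum_{j=1}^i\chi_{j-1}\prod_{j\le l<i}(1-\chi_l).$$
We obtain $O(|\log h|)$ cutoffs of two kinds.

- **Thin:** for some $1\le j<J$, the cutoff has scale $\theta_{j-1}$, and $|c_{j-1}|\le2\theta_{j-1}$ and $|c_j|\ge\theta_j$ on its support.
- **Good:** the cutoff has scale $\theta_0$, and either $Y=Y_0$ or $\max(|y|,|\tau|,|c_0|)\ge\theta_0$ on its support.

### 3.3. Thin cutoffs

Put $\theta=\theta_{j-1}$, and normalize so that $\|v\|+\hbar^{-1}\|\mathcal Pv\|=1$.

Fix $(y,\tau,\rho)$. We have $\partial_tc_{j-1}=c_j$, and $\partial_tc_j=O(1)$ if the corresponding time section of $\operatorname{supp}\pi$ is nonempty. So that section is covered by $O(\theta_j^{-1})$ intervals on which $|c_j|\ge\theta_j/2$. Its measure is therefore $O(\theta\theta_j^{-2})$.

Let $b$ be either $\pi$ or $\theta\partial_t\pi$. Then $\mathcal B=\int_{-3}^tb^2\,dt$ is $\theta\theta_j^{-2}$ times a cutoff of scale $\theta$. Apply (13) to $\mathcal B$ and pair with $v$. Since $\mathcal P$ is self-adjoint and $(b^w)^2=(b^2)^w+O(\hbar/\theta)$, we obtain
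$$\|\mathrm{Op}(b)v\|^2\lesssim\theta\theta_j^{-2}.$$
Applying (13) to $\pi$ now gives
$$\theta^{-1/2}\big(\|\mathrm{Op}(\pi)v\|+\theta\hbar^{-1}\|\mathcal P\,\mathrm{Op}(\pi)v\|\big)\lesssim\theta_j^{-1}.$$
This says that $\|U\mathrm{Op}(\pi)v\|_{\theta T}\lesssim\theta_j^{-1}\|u\|_T$. So a thin cutoff contributes $O(\theta_j^{-1}N(\theta_{j-1}T))$.

### 3.4. Good cutoffs

For a function $m$ of rescaled time, let $\mathcal K_m=\int m(t)e^{it\mathcal P/\hbar}dt$. Its kernel is $m(t-t')$ times the unitary propagator from time $t'$ to time $t$.

Choose a nonzero even $\phi\in C_c^\infty(-1,1)$ with $\hat\phi\ge0$. Put
$$m=e^{-|t|/\sigma}\phi(t/\sigma),\qquad m_0=\chi(t/\sigma')m,\qquad m_1=m-m_0.$$
Taking Fourier transforms gives
$$\mathcal K_m\approx\sigma\big(1+(\sigma\mathcal P/\hbar)^2\big)^{-1},\qquad|\mathcal K_{m_0}|\lesssim\sigma'\big(1+(\sigma'\mathcal P/\hbar)^2\big)^{-1}.$$

Let $A=\chi(|hD_x|/4)\,U\,\mathrm{Op}(\pi)$, where the first factor is written in the original variables. Then $\mathcal SA=\mathcal SU\mathrm{Op}(\pi)$. Let $\mathcal N(T')$ be the best constant in $\|\mathcal SAv\|_{L^2L^r}\le\mathcal N(T')\|Uv\|_{T'}$. The $TT^*$ argument gives, in the original variables,
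$$\mathcal N(\sigma T)^2\lesssim\mathcal N(\sigma'T)^2+\|TA\mathcal K_{m_1}A^*\|_{L^2L^{r'}\to L^2L^r}.\tag{15}$$
We also have $\mathcal N(T)\le\sigma^{-1/2}\mathcal N(\sigma T)$. Since $\sigma'\le\theta_0$, estimate (13) gives $\mathcal N(\sigma'T)\lesssim h^{-s_n}N(\sigma'T)$.

**Proposition 7.** *For a good cutoff, the kernel of $A\mathcal K_{m_1}A^*$ in the rescaled variables is $\lessapprox\hbar^{-(n+1)/2}$.*

Assume this for now. In the original variables, the kernel of $TA\mathcal K_{m_1}A^*$ is supported in $|t|,|t'|\le2T$, and its size is
$$\lessapprox Y^{-n}\hbar^{-\frac{n+1}2}=Y(hT)^{-\frac{n+1}2}\lesssim h^{-n}(h/T)^{\frac{n-1}2}.$$
The $L^2$ operator norm is $O(T)$. Since $1-\frac2r=\frac2{n-1}$, interpolation shows that the last term in (15) is
$$\lessapprox T\big(h^{-n}(h/T)^{\frac{n-1}2}\big)^{\frac2{n-1}}=h^{-2s_n}.$$
So a good cutoff contributes $O(\sigma^{-1/2}N(\sigma'T)+\mu^{-C})$. This proves Proposition 6.

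## 4. Proof of Proposition 7

We work in the rescaled variables. Put
$$\mathcal K=\mathcal K_{m_1},\qquad\Lambda=\theta_0^{-1},\qquad\ell=\mu^{-1/2}\hbar^{1/2}\le\mu^{1/2}.$$

### 4.1. Reduction to counting

A *packet* centered at $\omega=(t,x,y,\tau,\xi,\eta)$ is a function
$$\hbar^{-\frac{n+1}4}e^{i(-\tau\tilde t+\xi\cdot\tilde x+\eta\tilde y)/\hbar}\,\varphi\big(\hbar^{-1/2}(\tilde t-t,\tilde x-x,\tilde y-y)\big),$$
with $\varphi$ in a bounded subset of $C_c^\infty$. A partition of unity and Fourier series give a tight frame of packets $\phi_\omega$, indexed by $\omega\in\hbar^{1/2}\mathbb Z^{2n+2}$.

Fix the points $(t_i,x_i,y_i)$, $i=1,2$, at which the kernel is evaluated. Repeated use of (14) shows that all $\hbar\partial_{y_i}$-derivatives of the kernel are $O(h^{-C})$ on $y_i\ge0$, with $C$ independent of the order.

We may therefore replace evaluation at $y_i$ by integration against a mollifier $\psi_i$ supported in $(y_i,y_i+\hbar\Lambda^{-1/2})$. If the mollifier has enough vanishing moments, the error is $O(1)$. It remains to bound
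$$\langle\mathcal K\Phi_2,\Phi_1\rangle,\qquad\Phi_i=A^*(\delta_{t_i}\otimes\delta_{x_i}\otimes\psi_i).$$

The rescaled Hamiltonian of $U$ has bounded derivatives of order at least two. So $U$ transports packets along its Hamilton flow, with Schwartz tails [KT]. Let $\mathsf x_t(\rho)$ be the position component of that flow. The frame coefficients of $\Phi_i$ are then $O(\hbar^{-(n+1)/4})$. Their sum is negligible outside the set where
$$\begin{gathered}|t-t_i|+|y-y_i|+|\mathsf x_{t_i}(\rho)-x_i|\lesssim\ell,\qquad|\eta|\le\Lambda,\qquad|Y\xi/T|\le9,\\\operatorname{dist}\big((t,y,\tau,\rho),\operatorname{supp}\pi\big)\lesssim\ell.\end{gathered}\tag{16}$$
We write $\omega$ for the centers arising from $\Phi_1$, and $\omega'$ for those arising from $\Phi_2$. By symmetry and the support of $m_1$, we may assume $\sigma'/2\le t_1-t_2\le2\sigma$.

The relevant trajectories stay in a ball of radius $O(T)$ in the original variables. So on a convex set containing all relevant $\rho$ and $\rho'$,
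$$\partial_\rho\mathsf x_t=(I,\,2t\mathsf G)+O(T),\qquad\partial_\rho^2\mathsf x_t=O(1),\tag{17}$$
where $\mathsf G$ is a constant positive definite matrix.

Extend $\mathcal K$ and $\mathcal P$ by reflection, and put $e(\omega)=\tau-\eta^2-|y|\kappa(t,|y|,\rho)$. We have
$$\|\phi_\omega\|_{L^1L^2}\lesssim\hbar^{1/4},\qquad\|(\mathcal P-e(\omega))\phi_\omega\|_{L^1L^2}\lesssim\Lambda\hbar^{3/4}.$$
Also $\mathcal P\mathcal K_{m_1}=\mathcal K_{m_1}\mathcal P=i\hbar\mathcal K_{m_1'}$, and $\hbar/\sigma'\le\hbar^{1/2}$. Using these facts at most once on each side gives
$$|\langle\mathcal K\phi_{\omega'},\phi_\omega\rangle|\lessapprox\hbar^{1/2}\,\langle\hbar^{-1/2}e(\omega)\rangle^{-1}\langle\hbar^{-1/2}e(\omega')\rangle^{-1}.\tag{18}$$

**Counting claim.** *After discarding negligible matrix entries, for any $e_0,e_0'$ there are $\lessapprox\hbar^{-1/2}$ pairs $(\omega,\omega')$ satisfying (16) with $|e(\omega)-e_0|\le\hbar^{1/2}$ and $|e(\omega')-e_0'|\le\hbar^{1/2}$.*

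Summing (18) over $e_0,e_0'\in\hbar^{1/2}\mathbb Z$ costs only $|\log h|^2$. So the claim implies Proposition 7.

Each matrix entry is a sum of four half-space pairings, between the two packets and their mirror images. Reflection changes the center by $(y,\eta)\mapsto(-y,-\eta)$ and preserves $e$. A mirror image contributes only when $y=O(\ell)$, in which case its center still satisfies (16). It therefore suffices to count half-space pairings.

### 4.2. Coarse propagation

Fix a base point $(t_*,y_*,\tau_*,\rho_*)$ within distance $1$ of $\operatorname{supp}\pi$, and a scale $d\in\{\sigma,d_1,d_2\}$. Let
$$X=(t-t_*,\,y-y_*,\,\tau-\tau_*,\,\rho-\rho_*).$$
Let $V$ be $y\kappa$ times a cutoff in $(t,y,\rho)$ that equals $1$ on the unit ball about the base point. By (12), $V$ has bounded derivatives. Put $\mathcal P_*=\tau-\eta^2-V^w$.

We work on $|t-t_*|\le3\sigma$, $y\ge0$. Let $\mathcal V$ be the class of smooth $h$-dependent functions that vanish for $t\le t_*-2\sigma$ and satisfy
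$$\sup_t\|\eta^kX^\alpha F(t)\|\lesssim_{k,\alpha}\Lambda^kd^{|\alpha|}\quad\text{for all }k,\alpha.$$
If $\phi$ is a packet whose center has $|\eta|\le\Lambda$, $t=t_*$ and $|X|\lesssim d$, then $\hbar^{1/4}\phi\in\mathcal V$. Let $v=\mathcal EF$ be the forward solution of $\mathcal P_*v=i\hbar F$ with the boundary condition.

**Lemma 8.** *$\mathcal E$ maps $\mathcal V$ to $\mathcal V$.*

*Proof.* In $X$, replace $y$ by $d\,\vartheta(y/d)$, where $\vartheta$ is constant near $0$ and $\vartheta(y)=y$ for $y\ge1$. This leaves $\mathcal V$ unchanged, and makes $X^\alpha$ preserve the boundary condition. Put
$$A_k=\sum_{|\alpha|\le k}d^{-|\alpha|}\|X^\alpha v(t)\|,\qquad B_k=\sum_{|\alpha|\le k}d^{-|\alpha|}\|\eta X^\alpha v(t)\|.$$
Commuting $X^\alpha$ with $\mathcal P_*$ gives
$$\sum_{|\alpha|\le k}d^{-|\alpha|}\hbar^{-1}\|\mathcal P_*X^\alpha v\|\lesssim1+d^{-1}(A_{k-1}+B_{k-1}).$$
The identity $\|\eta w\|^2=\langle(\tau-V^w-\mathcal P_*)w,w\rangle$ then gives $B_{k-1}\lesssim1+A_k$. By the energy inequality,
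$$A_k(t)\lesssim d^{-1}\int_{t_*-2\sigma}^t(1+A_k).$$
Since $\sigma\le d$, Gronwall's inequality bounds $A_k$, and hence $B_k$. Difference quotients and truncated weights justify the computation. Higher powers of $\eta$ are bounded using the equation. ∎

The symbol $y\kappa-V$ vanishes near the base point, so $(\mathcal P-\mathcal P_*)v$ is negligible for $v\in\mathcal V$. We may thus replace the true propagator by $\mathcal E$.

The factor $m_1(t-t')$ does not affect which entries are negligible. Up to a negligible error, it is a superposition of functions $e^{i\nu t}e^{-i\nu t'}$ with $|\nu|\le\hbar^{-1/2}$, and these preserve packets.

We will also use the following observation. Let $Z$ be a polynomial differential operator with real symbol $z$, whose integration by parts on $y>0$ produces no boundary terms. Suppose $Z^*-z(\omega)$ maps packets at $\omega$ to $d_1^{-1/4}\hbar^{1/2}$ times packets at $\omega$. If $c$ is real and $|z(\omega)-c|\ge\ell$, a finite Neumann series inverts $Z^*-c$ on such packets, up to an arbitrarily high power of $h$. Hence, for $v$ of polynomial size,
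$$|\langle v,\phi_\omega\rangle|\lesssim_N|z(\omega)-c|^{-N}\|(Z-c)^Nv\|+O(h^\infty).\tag{19}$$

Apply this to the components of $X$, with base point at $\omega'$ and $d=\sigma$. We may discard all pairs except those with
$$|(y,\tau,\rho)-(y',\tau',\rho')|\le\sigma^{1/2}.\tag{20}$$
By (16), (17) and (20), both $\rho$ and $\rho'$ then lie in a set of diameter $O(1/\sigma')$. If $Y=Y_0$, then $\hbar\approx\mu^2$ and only $\lessapprox1$ pairs remain. This proves the counting claim for $Y=Y_0$.

### 4.3. Approximate constants of motion

Now let $Y>Y_0$. At a cost $\lessapprox1$ in the count, fix the coordinates $t,y,t',y'$ of the centers. Also confine $(\tau',\rho')$ to a ball of radius $\sigma$ about one admissible value $(\tau_c,\rho_*)$. Put $t_*=t'$ and $\kappa_0=c_0(t_*,\rho_*)$. There are three cases.

| Case | Condition | $(y_*,\tau_*)$ | $d$ |
|---|---|---|---|
| I (interior) | $y'\ge d_1$ | $(y',\tau_c)$ | $\sigma$ |
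| II (non-glancing) | $y'<d_1$, $\lvert\tau_c\rvert\ge d_2$ | $(0,\tau_c)$ | $d_1$ |
| III (glancing) | $y'<d_1$, $\lvert\tau_c\rvert<d_2$ | $(0,0)$ | $d_2$ |

In Case III we have $|\kappa_0|\gtrsim\theta_0$, because $\pi$ is good.

Let $\mathcal D=\partial_t+V_t\partial_\tau+V_\xi\cdot\partial_x-V_x\cdot\partial_\xi$. Consider $z=a+b\eta$, where $a$ and $b$ are functions of $X$. On the characteristic set $\eta^2=\tau-V$, the derivative of $z$ along the flow is $L_1+L_2\eta$, where
$$L_1=\mathcal Da-V_yb+2(\tau-V)b_y,\qquad L_2=\mathcal Db+2a_y.$$

**Lemma 9.** *For every $M$ there are real polynomials $z_j=a_j(X)+b_j(X)\eta$, $0\le j\le2n-2$, of degree at most $C_M$, with the following properties.*

1. *The corresponding $L_1$ and $L_2$ vanish to order $M$ at $X=0$.*
2. *In Cases II and III, $b_j=\partial_ya_j=0$ at $y=0$.*
3. *Every monomial of $z_0-\tau$ and of $z_j-\rho_j$ contains a factor $t-t_*$ or, in Cases II and III, a factor $y$.*
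4. *These monomials have coefficients $O(D)$ for $j=0$ and $O(TD)$ for $j\ge1$. Here $D$ equals $1$, $d_2^{-C_M}$, $\theta_0^{-C_M}$ in Cases I, II, III respectively.*

*Proof.* Start from $(a,b)=(\tau,0)$ or $(\rho_j,0)$. We remove the Taylor coefficients of $(L_1,L_2)$ in order of increasing weight. In each case it suffices to solve the equations given by the lowest-weight part of the linear map $(a,b)\mapsto(L_1,L_2)$.

*Case I.* Give $t-t_*$ weight $2$ and the other variables weight $1$. The lowest-weight part is $(a_t,b_t)$. Integrate from $t=t_*$.

*Case II.* Give $y$ weight $2$ and the other variables weight $1$. Since $V$ is divisible by $y$, the lowest-weight part is $(2\tau_*b_y,2a_y)$. Integrate from $y=0$.

*Case III.* Give $y$ and $\tau$ weight $3$ and the other variables weight $1$. Take $a$ of weight $w$ and $b$ of weight $w-1$. The lowest-weight parts have weights $w-1$ and $w-3$, and are
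$$(a_t+\mathcal Tb,\ 2a_y),\qquad\mathcal Tb=-\kappa_0b+2(\tau-\kappa_0y)b_y.$$
To obtain a prescribed pair $(f_1,f_2)$, set $a=a^0(t,\tau,\rho)+\frac12\int_0^yf_2$. We have
$$\mathcal Ty^k=-(2k+1)\kappa_0y^k+2k\tau y^{k-1}.$$
Descending induction on $k$ gives a polynomial $b$, divisible by $y$, that accounts for all positive powers of $y$ in the first equation. The remainder is independent of $y$. Integrating it from $t=t_*$ gives $a^0$.

In Cases II and III we have $b|_{y=0}=0$, so $L_2|_{y=0}=2a_y|_{y=0}$. This vanishes to order $M$. Subtracting $y\,a_y|_{y=0}$ from $a$ therefore gives property 2 and preserves property 1.

Property 3 holds by construction. The only divisions are by $\tau_*$ in Case II and by $\kappa_0$ in Case III. For $j\ge1$, the initial error is a $\rho$-derivative of $V$, whose Taylor coefficients are $O(T)$ by (12). Linearity gives property 4. ∎

Choose $M$ with $d^M\le h$. It depends only on the exponent of $d$. The scales appearing in $D$ and $\Lambda$ are chosen after $d$, so we can arrange that
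$$D\Lambda^{2C_M+4}\le d_1^{-1/4}.\tag{21}$$

**Lemma 10.** *The matrix entry is negligible unless $|z_j(\omega)-z_j(\omega')|\le\ell$ for every $j$.*

*Proof.* Drop the index $j$ and put $Z=a^w+b^w\eta$. In Case I, multiply $a$ and $b$ by $1-\chi(4y/d_1)$, after subtracting from $a$ its value at the base point. This cutoff equals $1$ on the supports of both packets. In every case $Z$ preserves both boundary conditions and produces no boundary terms.

Let $\mathcal A$ be the class of finite sums of operators $c^w(X/d)^\alpha(\eta/\Lambda)^k$, where $c=c(t,y,\rho)$ satisfies $|\partial^\beta c|\lesssim d^{-|\beta|}$. This class is an algebra and preserves $\mathcal V$. Also $[\mathcal A,\mathcal A]\subset\hbar d^{-2}\mathcal A$. Up to an additive constant, $Z\in D\Lambda\mathcal A$.

The symbol calculus, with $\eta^2=\tau-V^w-\mathcal P_*$, gives
$$[\mathcal P_*,Z]\in i\hbar\big(L_1^w+L_2^w\eta-2b_y^w\mathcal P_*\big)+\hbar^2D\Lambda\mathcal A.$$
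By Taylor's formula, $L_i^w\in d^MD\mathcal A\subset\hbar D\mathcal A$. In Case I, the extra terms caused by the cutoff are supported where $|y-y_*|\ge d_1/2\gg d$. They lie in $h^N\mathcal A$ for every $N$.

Uniqueness for the forward problem now gives, on $\mathcal V$,
$$[Z,\mathcal E]=\hbar D\Lambda(\mathcal EA_1+\mathcal EA_2\mathcal E),\qquad A_1,A_2\in\mathcal A.$$
We have $\hbar d^{-2}\le\hbar^{1/2}$. By induction and Lemma 8, $\operatorname{ad}_Z^k\mathcal E$ maps $\mathcal V$ into $(D\Lambda\hbar^{1/2})^k\mathcal V$.

Let $c=z(\omega')$. By (21), $Z-c$ maps packets at $\omega'$ to $d_1^{-1/4}\hbar^{1/2}$ times packets at $\omega'$. Expand
$$(Z-c)^N\mathcal E=\sum_k\binom Nk(\operatorname{ad}_Z^k\mathcal E)(Z-c)^{N-k}.$$
This gives
$$\|(Z-c)^N\mathcal E\phi_{\omega'}\|\lesssim_N\hbar^{-1/4}(d_1^{-1/4}\hbar^{1/2})^N.$$
Since $d_1^{-1/4}\hbar^{1/2}/\ell\le\mu^{1/4}$, the lemma follows from (19). ∎

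### 4.4. The count

Fix $e_0,e_0'$ as in the counting claim. Up to errors $O(\hbar^{1/2})$,
$$\tau=e_0+\eta^2+|y|\kappa(t,|y|,\rho),\qquad\tau'=e_0'+\eta'^2+|y'|\kappa(t',|y'|,\rho').$$
Substitute these expressions into the $z_j$. We have $|t-t_*|\lesssim\sigma$, and in Cases II and III we have $|y|,|y'|\lesssim d_1$. By Lemma 9, (12) and (21),
$$z_j(\omega)=\rho_j+O_{C^2}(T)\quad(j\ge1),\qquad z_0(\omega)=\text{const}+\eta^2+O_{C^2}(d_1^{1/2}).\tag{22}$$
These bounds hold as functions of $(\eta,\rho)$ on $|\eta|\le2\Lambda$, $|\rho-\rho_*|\le3\sigma^{1/2}$. The same bounds hold for $\omega'$.

Consider the following $4n-4$ equations for $(\rho,\rho')$:
$$\mathsf x_{t_1}(\rho)=x_1,\qquad\mathsf x_{t_2}(\rho')=x_2,\qquad z_j(\omega)=z_j(\omega')\quad(1\le j\le2n-2).\tag{23}$$
By (17) and (22), their Jacobian is within $O(T)$ of a constant matrix. That matrix has inverse of norm $O(1/\sigma')$, because $t_1-t_2\gtrsim\sigma'$. Recall that $T\le\mu\ll\sigma'$. The dependence of the equations on $(\eta,\eta')$ is $O(T)$ in $C^2$.

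Every remaining pair solves (23) up to $O(\ell)$, by (16) and Lemma 10. Suppose at least one pair remains. The contraction principle then gives a unique exact solution $(\bar\rho,\bar\rho')(\eta,\eta')$ for all $(\eta,\eta')\in[-2\Lambda,2\Lambda]^2$. Its first two derivatives are $O(T\sigma'^{-3})=o(1)$.

Every remaining pair has $(\rho,\rho')$ within $O(\ell/\sigma')$ of this solution. So $(\eta,\eta')$ determines the other coordinates of the pair, up to $\lessapprox1$ choices.

It remains to count the values of $(\eta,\eta')$. Let $f(\eta,\eta')$ be $z_0(\omega)-z_0(\omega')$, evaluated at $(\bar\rho,\bar\rho')$. By Lemma 10, the remaining pairs satisfy $|f|\lesssim\ell/\sigma'$. By (22),
$$\nabla^2f=\operatorname{diag}(2,-2)+o(1),\qquad|\nabla f|\lesssim\Lambda.$$
Thus $\nabla f$ is bi-Lipschitz. Each set $\{|\nabla f|\approx2^{-k}\}$ has diameter $O(2^{-k})$, and so meets $\{|f|\le\varepsilon\}$ in area $O(\varepsilon)$. The set $\{|\nabla f|\le\varepsilon^{1/2}\}$ also has area $O(\varepsilon)$. Therefore
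$$|\{|f|\le\varepsilon\}|\lesssim\varepsilon\log(\Lambda/\varepsilon).$$

Take $\varepsilon=C\Lambda\ell/\sigma'\lessapprox\hbar^{1/2}$. This sublevel set contains the square of side $\hbar^{1/2}$ about each remaining lattice point $(\eta,\eta')$. Hence there are $\lessapprox\hbar^{-1/2}$ such points.

This proves the counting claim and Proposition 7, and completes the proofs of Theorems 2 and 1. ∎
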